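\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage{yhmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\newcommand{\Dc}{\wideparen{\mathcal{D}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\RG}{\mathrm{R}\underline{\Gamma}}

\begin{document}
\title[Constructibility of holonomic modules]{Constructibility and finite length for holonomic $\wideparen{\mathcal{D}}$-modules}
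\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a holonomic $\Dc$-module on a smooth projective variety over a discretely valued $p$-adic field is given by integrable connections along an algebraic stratification, and that it has finite length.\\
Over $\mathbb{Q}_p$, both statements turn out to be false on the closed bidisk, where we construct a holonomic module whose tensor product with its dual is not even coadmissible.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, for instance $\mathbb{Q}_p$. Ardakov--Wadsley \cite{AW1}, \cite{AW2} attached to each smooth rigid analytic $K$-variety a sheaf $\Dc$ of differential operators of infinite order, whose \emph{coadmissible} modules take the place of coherent $\D$-modules.

Classically, holonomic modules are stable under the six operations, have finite length, and become integrable connections on the strata of a stratification. It has been difficult to find such a class of $\Dc$-modules. The weakly holonomic modules of Ardakov--Bode--Wadsley \cite{ABW} can have infinite length and infinite-dimensional fibres. Moreover, Bitoun--Bode \cite{BB} showed that the direct image of the connection $x^\lambda$ on the punctured disk is not coadmissible when $\lambda$ is of type zero.

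Following Caro \cite{Caro}, Bode \cite{Hol} therefore calls a module \emph{holonomic} if it stays coadmissible under every succession of smooth pullbacks, local cohomology functors and dualities. He proves stability under five of the six operations. The definition gives no direct information on the structure of these modules. In \cite[section 1]{Hol}, Bode expresses the hope that they are constructible out of integrable connections, and that this will lead to stability under tensor products. Their finite length and weak holonomicity are recorded as open in the introductions of \cite{Reichardt} and \cite{BW}.

In this paper, we determine the structure of holonomic modules on projective varieties (see Theorems \ref{main} and \ref{simples}). These include flag varieties, the case relevant to representation theory.
\begin{theorem}\label{intromain}
Let $X$ be a smooth projective $K$-variety and let $\M$ be a holonomic $\Dc_X$-module.
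\begin{enumerate}[(i)]
\item There is a finite partition of $X$ into smooth locally closed algebraic subvarieties $i_\alpha: X_\alpha\to X$ such that all cohomology sheaves of all $i_\alpha^!\M$ are integrable connections.
\item $\M$ is weakly holonomic and has finite length as a coadmissible module.
\item Each composition factor of $\M$ is the minimal extension of a simple integrable connection on a smooth locally closed algebraic subvariety.
\end{enumerate}
\end{theorem}
One might expect this to follow from a local statement on affinoids. Over $\mathbb{Q}_p$ there is no such statement, and the same example gives a negative answer to the tensor product problem of \cite{Hol} (see Theorem \ref{exotic}).
\begin{theorem}\label{introexotic}
Suppose that the residue field of $K$ is finite or countable, and let $X=\Sp K\langle x,y\rangle$. There is a holonomic $\Dc_X$-module $\M$ of infinite length which is not an integrable connection on any non-empty Zariski open subset. The complex $\M\widetilde{\otimes}^{\mathbb{L}}_{\OO_X}\DD\M$ does not have coadmissible cohomology.
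\end{theorem}
The closest earlier result is due to Reichardt \cite{Reichardt}, who proves finite length for completions of holonomic modules over the ring of finite order operators. As he does, we write $\M=\varprojlim\M_n$ and obtain finite length from a bound on the multiplicities of the $\M_n$ which is uniform in $n$. Characteristic cycles on curves are studied by Hallopeau \cite{Hallopeau}, and an arithmetic counterpart of weak holonomicity in (ii) is Caro's theorem \cite{Caro2}. In our situation there is no module of finite order from which a uniform bound could be inherited. Moreover, each $\M_n$ has its own bad locus, and these loci might together contain every point that is algebraic over $K$.

The proof of Theorem \ref{intromain} has three steps. In section 3, we show that the fibres at $K$-rational points already bound the generic ranks of the $\M_n$; this rests on the fact that the valuation ring of $K$ has positive capacity. In section 4, we express the multiplicities of a module on $\PP^d$ through the ranks of its Radon transforms, by an index formula in the spirit of Dubson--Kashiwara and Franecki--Kapranov \cite{FK}. In section 5, we use that the $n$th ring of differential operators is commutative modulo the $n$th power of a uniformizer. Bounded multiplicities then allow us to take a limit of the supports of the $\M_n$, which yields an algebraic hypersurface in characteristic zero containing the singularities. Theorem \ref{introexotic} is proved in section 6.

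We do not determine which connections occur in Theorem \ref{intromain}.(iii); by \cite{BB}, this involves Diophantine conditions. We also do not treat proper varieties which are not projective, or fields which are not discretely valued.

Appendix A contains two elementary estimates over the Tate algebra, and Appendix B some facts on infinite products of coadmissible modules.

\section{General setup}
Let $R$ be the valuation ring of $K$, $\pi$ a uniformizer and $k=R/\pi$. We normalize the valuation by $\val(\pi)=1$.
\subsection{Holonomic modules}
We use the derived category and the functors of \cite{Six}, \cite{Hol}. All our $\mathcal{C}$-complexes are bounded, so that a \textbf{$\mathcal{C}$-complex} is a bounded complex with coadmissible cohomology.
\begin{definition}[{see \cite[Definitions 4.1, 5.1]{Hol}}]
A $\mathcal{C}$-complex $\M$ on $X$ is \textbf{$0$-holonomic} if $\RG_Zf^!\M$ is a $\mathcal{C}$-complex for every smooth morphism $f: X'\to X$ and every divisor $Z\subset X'$. It is \textbf{holonomic} if it remains a $\mathcal{C}$-complex under every finite succession of such functors $f^!$, $\RG_Z$ and of the duality functor $\DD$.
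\end{definition}
\begin{theorem}[{\cite[Theorems 2.6, 3.12, 5.10, 5.12, Proposition 3.2, section 4]{Hol}}]\label{bode}\leavevmode
\begin{enumerate}[(i)]
\item $\mathcal{C}$-complexes satisfy Kashiwara's equivalence, and are preserved by $\DD$, by $f^!$ for smooth $f$ and by $f_+$ for projective $f$. For smooth $f$, the functors $f^!$ and $\DD$ commute up to a shift determined by the relative dimension.
\item Both $0$-holonomic and holonomic complexes are preserved by $f^!$ for arbitrary $f$, by $f_+$ for projective $f$, and by $\RG_Z$. They satisfy base change for projective direct images, and $\RG_Z\cong i_+i^!$ on them if $i: Z\to X$ is a smooth closed subvariety.
\item Integrable connections are holonomic. On holonomic complexes, $\DD$ commutes with projective direct images.
\end{enumerate}
\end{theorem}
\begin{lemma}\label{subquot}
Let $j: U\to X$ be the complement of a divisor, and let $\E'\subseteq\E$ be coadmissible $\Dc_U$-modules. If $j_*\E$ is coadmissible, then so is $j_*\E'$. The cohomology sheaves of a $0$-holonomic complex, and their coadmissible subquotients, are $0$-holonomic.
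\end{lemma}
\begin{proof}
We can assume that $X$ is affinoid with free tangent sheaf and that the divisor is principal. The proofs of \cite[Lemma 2.12, Proposition 2.15]{BB} apply to any coadmissible $\Dc_U$-module. By the first, $\E'(U)$ is closed in $\E(U)$ for the canonical $\Dc(X)$-topology, hence coadmissible over $\Dc(X)$ by \cite[Lemma 3.6]{ST}. By the second, $j_*\E'$ is coadmissible.

Coadmissible modules are $j_*$-acyclic, as $U$ is quasi-Stein, and smooth pullback is exact up to a shift. So the last claim follows from the first and the triangle $\RG_Z\to\mathrm{id}\to\mathrm{R}j_*j^{-1}$.
\end{proof}
\begin{lemma}\label{pullback}
Let $\gamma: Y\to S$ be a morphism of smooth affinoids, $I$ the ideal of its graph, and $\N$ a $0$-holonomic $\Dc_S$-module. Put $N'=\OO(Y)\widehat{\otimes}_K\N(S)$. Then $\gamma^*\N(S):=N'/IN'$ is a coadmissible $\Dc(Y)$-module, and its canonical topology is the quotient topology. In particular, $\mathfrak{m}\N(S)$ is closed of finite codimension in $\N(S)$ for each maximal ideal $\mathfrak{m}$ of $\OO(S)$.
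\end{lemma}
\begin{proof}
Up to a shift, $\gamma^!\N$ is computed by tensoring the pullback of $\N$ to $Y\times S$ with a finite locally free resolution of the graph (see the proof of \cite[Proposition 3.2]{Hol}). The terms of this complex have no higher cohomology on affinoids, and neither do its cohomology sheaves, which are coadmissible on $Y$. Hence the top cohomology sheaf has global sections $N'/IN'$. The surjection onto it from $N'$ is a bounded map of Fr\'echet spaces, hence continuous and open.
\end{proof}

\subsection{Lattices and ranks}
Let $\mathbb{X}$ be a smooth $R$-scheme of finite type with irreducible special fibre $\mathbb{X}_k$ of dimension $d$, and let $X$ be the generic fibre of its formal completion. For $n\geq1$, let $\D_n^\circ$ be the $\pi$-adic completion of the sheaf of rings generated by $\OO_{\mathbb{X}}$ and $\pi^n\mathcal{T}_{\mathbb{X}}$, and let $\D_n=\D_n^\circ[1/\pi]$. Sending a vector field $\theta$ to $\pi^n\theta$ gives an isomorphism of rings
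\begin{equation}\label{comm}
\Sym(\mathcal{T}_{\mathbb{X}})/\pi^n\cong\D_n^\circ/\pi^n.
\end{equation}
A coadmissible $\Dc_X$-module $\M$ amounts to a compatible system of coherent $\D_n$-modules $\M_n$, its \textbf{levels}, and $\M\mapsto\M_n$ is exact. A \textbf{lattice} in $\M_n$ is a coherent $\D_n^\circ$-submodule $\M_n^\circ$ which spans it over $K$. Lattices exist (compare \cite[3.4.5]{Berthelot}), and the \textbf{reduction} $\overline{\M}_n=\M_n^\circ/\pi$ is a coherent sheaf on $T^*\mathbb{X}_k$. Bernstein's inequality \cite[Corollary 7.4]{AWAnn} states that
\begin{equation}\label{bernstein}
\M_n\neq0\ \Longrightarrow\ \dim\Supp\overline{\M}_n\geq d.
\end{equation}
Let $\chi$ be an additive function on a Serre subcategory of coherent sheaves on $T^*\mathbb{X}_k$, and let $\mathcal{Q}$ be a coherent $\D_n^\circ$-module with $\mathcal{Q}/\pi$ in this subcategory. By the usual Herbrand quotient argument,
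\begin{equation}\label{herbrand}
\chi(\mathcal{Q}/\pi)-\chi(\mathcal{Q}[\pi])
\end{equation}
is defined, depends only on $\mathcal{Q}[1/\pi]$, and is additive in it.

Let $F$ be the completed residue field of $X$ at the point defined by the generic point of $\mathbb{X}_k$, and write $F\widehat{\otimes}\M_n$ for the completed tensor product over $\OO$, computed on any non-empty affine open of $\mathbb{X}_k$.
\begin{definition}
The \textbf{rank} of $\M_n$ is $\rk\M_n=\dim_F(F\widehat{\otimes}\M_n)\in\mathbb{N}\cup\{\infty\}$. We set $\rk\M=\sup_n\rk\M_n$.
\end{definition}
Equivalently, $\rk\M_n$ is the generic rank of $\overline{\M}_n$ over $\OO_{\mathbb{X}_k}$. It does not decrease with $n$, since $F\widehat{\otimes}\M_{n+1}\to F\widehat{\otimes}\M_n$ has dense image.

\section{Ranks and fibres}
Let $A=K\langle t\rangle$, and let $W_n$ be the global sections of $\D_n$ on the disk $\Sp A$. This is a Banach $A$-module with orthonormal basis $(\pi^n\partial)^j$, $j\geq0$. If $\phi$ is a bounded $A$-linear map between modules with orthonormal bases and $c\in R$, we write $\phi_c$ for its reduction modulo $t-c$, so that $\|\phi_c\|\leq\|\phi\|$.

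The ring $W_n$ has global dimension one (\cite[Theorem A.1]{Aus}). Its finitely generated modules have finite free resolutions, because a second syzygy of a lattice has projective, hence free, reduction over $k[t,\xi]$. So submodules of finite free modules are stably free, and each finitely generated module has a resolution of the form $0\to W_n^b\to W_n^a$.
\begin{proposition}\label{disk}
Let $N$ be a coadmissible $\Dc(\Sp A)$-module and let $r\leq\rk N$ be an integer. Then each ball $c_0+\pi^sR\subseteq R$ contains some $c$ with $\dim_KN/(t-c)N\geq r$.
\end{proposition}
\begin{proof}
Choose $n$ with $\rk N_n\geq r$. As $N$ is dense in $N_n$, there are $v_1,\dots,v_r\in N$ mapping to a lattice of $N_n$ with reductions linearly independent over $k[t]$. They define an isometry $A^r\to N_n$. A resolution $0\to W_n^{b_0}\to W_n^{a_0}$ of $N_n$, together with lifts of the $v_i$, thus gives an injective $A$-linear map with closed image
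\begin{equation*}
\phi_0: W_n^{b_0}\oplus A^r\to W_n^{a_0}.
\end{equation*}
Choose $0<\epsilon\leq1$ with $\|\phi_0z\|\geq\epsilon\|z\|$ for all $z$. Approximating the matrix of the resolution and the lifts by elements of $K[t,\partial]$, we find $w_0\geq0$ and a map $\phi_1$ with $\|\phi_0-\phi_1\|<\epsilon$ which sends each basis vector to a finite combination of basis vectors with coefficients in $K[t]$ of degree at most $w_0$.

Now fix
\begin{equation*}
m>n+(s+2)b_0w_0,
\end{equation*}
and choose a resolution $0\to W_m^b\to W_m^a$ of $N_m$ and lifts of the $v_i$. By flat base change we obtain a second resolution of $N_n$, and a map $\phi: W_n^b\oplus A^r\to W_n^a$. All norms below are those of level $n$. Let $E_T$ be the sum of $A^r$ and the elements of order at most $T$ in $W_n^b$, and let $\Pi$ be the coordinate projection onto it. We claim that there are constants $C,w$, and for each $T$ some $\Delta_T\in A$ of norm one, such that
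\begin{align}
\deg\overline{\Delta}_T&\leq w_0\big(b_0(T+w+1)+r\big),\label{degree}\\
|\Delta_T(c)|\cdot\|z\|&\leq C\|\phi_cz\|\quad\text{for all } c\in R,\ z\in E_T/(t-c)E_T.\label{lower}
\end{align}
The point is that the coefficient of $T$ in \eqref{degree} does not depend on $m$.

Choose a $W_n$-linear map $\tau: W_n^a\to W_n^{a_0}$ lifting the identity of $N_n$. There is a unique $\sigma$ with $\phi_0\sigma=\tau\phi$. It restricts to a $W_n$-linear map $W_n^b\to W_n^{b_0}$ and induces the identity on the quotients $A^r$. Put
\begin{equation*}
V=W_n^{b_0}\oplus A^r\oplus W_n^a,\qquad\iota=(\sigma,\phi): W_n^b\oplus A^r\to V,\qquad\Psi=\phi_0\oplus\mathrm{id},
\end{equation*}
so that $\Psi\iota=(\tau\phi,\phi)$. The mapping cone $0\to W_n^b\to W_n^{b_0}\oplus W_n^a\to W_n^{a_0}\to0$ of our map of resolutions is split exact. Hence $\iota$ has a bounded $A$-linear left inverse $\kappa$.

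Let $\Pi'$ be the coordinate projection of $V$ onto the sum $E'$ of $A^r$ and the elements of order at most $T+w$. Approximating the finitely many entries of $\iota$ by operators of finite order shows that $\|(1-\Pi')\iota\Pi\|\to0$ as $w\to\infty$, uniformly in $T$. We can therefore fix $w$ such that
\begin{equation*}
\Theta=1-(1-\Pi')\iota\Pi\kappa
\end{equation*}
satisfies $\|\Theta-1\|<\epsilon/\max(1,\|\Psi\|)$ for all $T$. Then $\Theta$ and all $\Theta_c$ are isometric automorphisms, and $\Theta\iota(E_T)\subseteq E'$. The map $\Phi=\Psi\Theta^{-1}|_{E'}$ satisfies $\|\Phi z\|\geq\epsilon\|z\|$, and its distance from $(\phi_1\oplus\mathrm{id})|_{E'}$ is less than $\epsilon$. Lemma \ref{minors} now provides $\Delta_T$. It satisfies \eqref{degree}, as the basis vectors of $W_n^a$ contribute degree zero. For $z\in E_T/(t-c)E_T$ we get
\begin{equation*}
\max(1,\|\tau\|)\,\|\phi_cz\|\geq\|\Phi_c\Theta_c\iota_cz\|\geq\epsilon\,|\Delta_T(c)|\,\|\kappa\|^{-1}\|z\|,
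\end{equation*}
which proves the claim.

Suppose that $\dim N/(t-c)N<r$. Then $\sum\alpha_iv_i\in(t-c)N$ for some $\alpha\in K^r$ of norm one, so $\phi_c(B,\alpha)=0$ for some $B\in W_m^b$. If $B_T$ is the truncation of $B$ at order $T$, the level $n$ norm of $B-B_T$ is $O(|\pi|^{(m-n)T})$. Applying \eqref{lower} to $(B_T,\alpha)$ gives
\begin{equation*}
\liminf_{T\to\infty}\frac{\val\Delta_T(c)}{T}\geq m-n>(s+2)b_0w_0.
\end{equation*}
By \eqref{degree} and Lemma \ref{capacity}, this cannot hold for every $c\in c_0+\pi^sR$.
\end{proof}
Let $G=\mathrm{SL}_{d+1}$ over $R$, with Lie algebra $\g$, and let $S$ be the generic fibre of its formal completion. Thus $S$ is an affinoid with $S(K)=G(R)$.
\begin{theorem}\label{finiterank}
Every $0$-holonomic $\Dc_S$-module $\N$ has finite rank.
\end{theorem}
\begin{proof}
Write $N=\N(S)$ and $h(g)=\dim N/\mathfrak{m}_gN$ for $g\in G(R)$. This is finite by Lemma \ref{pullback}. By Baire's theorem, it suffices to show that $\{h\geq r\}$ is open and dense in $G(R)$ for each integer $r\leq\rk N$.

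Every functional on $N/\mathfrak{m}_gN$ is continuous, so $h(g)$ is the supremum over $n$ of the codimension $h_n(g)$ of the closure of $\mathfrak{m}_gN_n$ in $N_n$. View $z\in p^2\pi^n\g$ as a left invariant vector field. Then $\exp(z)$ is a unit in $\D_n(S)$, and conjugation by it acts on $\OO(S)$ as right translation by the matrix $e^z$. These matrices form a neighbourhood of $1$ in $G(R)$. So $h_n$ is locally constant, and $\{h\geq r\}$ is open.

For density, let $g_0\in G(R)$ and choose $n$ with $\rk N_n\geq r$. By generic freeness, there is $q\in R[G]$ with $\overline{q}\neq0$ such that $\overline{N}_n[1/\overline{q}]$ is free over $k[G][1/\overline{q}]$. Let $\mathcal{B}$ be the completion of $R[G][1/q]$. Then $\mathcal{B}\widehat{\otimes}N_n^\circ$ is $\pi$-torsionfree with free reduction. It is thus topologically free, and surjects onto $\mathcal{B}^r$.

A suitable product of elementary matrices defines a morphism $\psi:\mathbb{A}^l_R\to G$ with $\psi(0)=1$ which is surjective on special fibres. For large $e$, the curve
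\begin{equation*}
\gamma:\mathbb{A}^1_R\to G,\qquad\gamma(t)=g_0\,\psi(t^e,t^{e^2},\dots,t^{e^l}),
\end{equation*}
satisfies $\gamma(0)=g_0$ and $\overline{q\circ\gamma}\neq0$. It therefore induces a continuous homomorphism from $\mathcal{B}$ to the completed fraction field $F_1$ of $A$. With Lemma \ref{pullback}, we obtain a continuous $A$-linear map $\gamma^*N\to F_1^r$ whose image spans. It extends to some level of $\gamma^*N$, so $\rk\gamma^*N\geq r$. The fibre of $\gamma^*N$ at $c\in R$ is $N/\mathfrak{m}_{\gamma(c)}N$. Hence Proposition \ref{disk} gives points $c$ arbitrarily close to $0$ with $h(\gamma(c))\geq r$.
\end{proof}

\section{Multiplicities on projective space}
In this section and the next, $\PP=\PP^d_R$ with $d\geq2$ and $p\nmid d+1$. We use the same letter for its generic fibre. The moment map $\mu: T^*\PP\to\g^*$ is proper. It contracts the zero section, and identifies the complement of the zero section with the nilpotent matrices of rank one.

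If $H$ is a coherent sheaf on an affine space with support of dimension at most $a$, we write $\deg_aH$ for the degree of its $a$-dimensional cycle. For complexes, we take the alternating sum over the cohomology sheaves.

Let $L\subseteq\PP$ be a non-empty coordinate subspace, possibly $\PP$ itself, and let $\Lambda_L\subset T^*\PP$ be its conormal bundle.
\begin{lemma}\label{index}
Let $\F$ be a coherent sheaf on $T^*\PP_k$ with support of dimension at most $d+a$, where $a\geq0$. Let $\F'$ be its pullback under the action of the generic point of $G_k$, a sheaf on $T^*\PP_{k(G)}$. Then the complexes
\begin{equation*}
\mathcal{K}_L=\mathrm{R}\mu_*(\F'\otimes^{\mathbb{L}}\OO_{\Lambda_L}\otimes\omega_L)
\end{equation*}
have support of dimension at most $a$, and $\deg_{d+a}\mu_*\F=\sum_L\deg_a\mathcal{K}_L$.
\end{lemma}
\begin{proof}
Let $\mathfrak{t}\subset\g$ be the diagonal subalgebra and $\Lambda=\mu^{-1}(\mathfrak{t}^\perp)$. On a standard chart, $\Lambda$ is cut out by the regular sequence $x_1\xi_1,\dots,x_d\xi_d$, so $\OO_\Lambda$ has a basis of monomials $x^\alpha\xi^\beta$ with $\alpha$ and $\beta$ of disjoint support. Filter $\OO_\Lambda$ by the ideals of the unions of all coordinate subspaces of a given dimension, that is, by the size of the support of $\alpha$. The associated graded sheaf is $\bigoplus_L\OO_{\Lambda_L}(-\partial L)$, where $\partial L$ is the union of the coordinate hyperplanes of $L$. Note that $\OO_L(-\partial L)\cong\omega_L$.

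Let $Y$ be the closure of $\mu(\Supp\F')$ in the projective completion of $\g^*$. Its part at infinity has dimension at most $d+a-1$, and lies in the $G$-homogeneous variety $\PP(T^*\PP)$ of dimension $2d-1$. Since $\PP(\Lambda)$ has dimension $d-1$, Kleiman's theorem \cite{Kleiman} shows that $Y$ meets $\mathfrak{t}^\perp$ at infinity in dimension at most $a-1$. So $Y\cap\mathfrak{t}^\perp$, which contains the support of each $\mathcal{K}_L$, has dimension at most $a$.

By the filtration and the projection formula, $\sum_L\deg_a\mathcal{K}_L$ is $\deg_a$ of the Koszul complex of $\mathfrak{t}$ acting on $\mathrm{R}\mu_*\F'$. The higher direct images are finite-dimensional, so they contribute zero. Extend $\mu_*\F'$ to a coherent sheaf supported on $Y$. Its Koszul complex has as Hilbert polynomial the $d$th difference of the Hilbert polynomial of this sheaf, and its cohomology has no $a$-dimensional component at infinity. Comparing coefficients in degree $a$ gives the formula.
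\end{proof}
The action map $\alpha_L: G\times L\to\PP$ is smooth over $R$. Let $\mathrm{pr}: S\times L\to S$ be the projection. For a coadmissible $\Dc_\PP$-module $\M$, the global sections of the Radon transform $\mathrm{pr}_+\alpha_L^!\M$ are, up to a shift, the \v{C}ech complex $C_L$ of the relative de Rham complex $\Omega_L^\bullet\otimes\alpha_L^*\M$ for the standard covering of $L$. Here $\alpha_L^*$ is the completed pullback.

Given a lattice $\M_n^\circ$, form the complex $C_{L,n}^\circ$ in the same way from the coherent $\D_n^\circ$-module $\alpha_L^*\M_n^\circ$, with de Rham differential $\pi^n\nabla$. It consists of $\pi$-torsionfree $\D_n^\circ(S)$-modules. After inverting $\pi$, a rescaling identifies it with the complex $C_{L,n}$ formed from $\M_n$ and $\nabla$.
\begin{lemma}\label{levels}
The $\D_n^\circ(S)$-modules $H^i(C_{L,n}^\circ)$ are finitely generated, and $H^i(C_{L,n})$ is the $n$th level of $H^i(C_L)$.
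\end{lemma}
\begin{proof}
This is the standard argument for projective direct images. Let $\mathcal{Q}$ be a $\pi$-torsionfree coherent $\D_n^\circ$-module on $G\times L$. The cotangent bundle of $G\times L$ is projective over an affine scheme, with $\OO_L(1)$ ample. So for large $j$, the twist $(\mathcal{Q}/\pi)(j)$ is globally generated and has no higher cohomology. Its sections therefore lift, and $\mathcal{Q}$ is a quotient of a finite sum of modules $\D_n^\circ\otimes\OO(-j)$.

For $\D_n^\circ\otimes\OO(-j)$, the \v{C}ech--de Rham complex has cohomology
\begin{equation*}
\D_n^\circ(S)\otimes_RH^{i-\dim L}(L,\omega_L(-j)).
\end{equation*}
Descending induction on $i$ now proves finite generation for all $\mathcal{Q}$. As the transition maps between levels are flat, it also proves that
\begin{equation*}
\D_n(S)\otimes_{\D_{n+1}(S)}H^i(C_{L,n+1})\cong H^i(C_{L,n}).
\end{equation*}
Finally $C_L=\varprojlim C_{L,n}$, and $\varprojlim^1$ vanishes on the terms and on the cohomology by \cite[Theorem B]{ST}. Hence $H^i(C_L)=\varprojlim H^i(C_{L,n})$.
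\end{proof}
If $\dim\Supp\overline{\M}_n\leq d$, we define the \textbf{multiplicity}
\begin{equation*}
e(\M_n)=\deg_d\mu_*\overline{\M}_n+\rk\M_n.
\end{equation*}
It is independent of the lattice and additive by \eqref{herbrand}. It is positive for $\M_n\neq0$ by \eqref{bernstein}: the zero section contributes to the second term, and any other $d$-dimensional component to the first.
\begin{theorem}\label{bounded}
Let $\M$ be a $0$-holonomic $\Dc_\PP$-module. Then $\dim\Supp\overline{\M}_n\leq d$ for all $n$, and $\sup_ne(\M_n)<\infty$.
\end{theorem}
\begin{proof}
By Theorem \ref{bode}, Lemma \ref{subquot} and Theorem \ref{finiterank}, each $H^i(C_L)$ has finite rank. Taking for $L$ a point shows that $\rk\M<\infty$.

Suppose that $\F=\overline{\M}_n$ is non-zero, with support of dimension $d+a$. Use the action map $\alpha: G\times\PP\to\PP$ to identify $\alpha^*\mathcal{T}_\PP$ with the tangent sheaf of the second factor. By \eqref{comm}, the relative de Rham complex reduces modulo $\pi$ to the Koszul complex of $\mathcal{T}_L$ acting on $\alpha_L^*\F$, twisted by $\omega_L$ and shifted by $\dim L$. As $\alpha_L$ is flat, this computes the derived restriction to $\Lambda_L$. A left invariant vector field $z$ on $G$ is sent by $\mathrm{d}\alpha$ to the vector field that $z$ defines on the second factor, so it acts through $\mu$. Thus, as complexes of $k(G)[\g^*]$-modules,
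\begin{equation*}
k(G)\otimes_{k[G]}C_{L,n}^\circ/\pi\cong\mathcal{K}_L[-\dim L].
\end{equation*}
Combining Lemma \ref{index} with \eqref{herbrand} and the exact sequences
\begin{equation*}
0\to H^i(C_{L,n}^\circ)/\pi\to H^i(C_{L,n}^\circ/\pi)\to H^{i+1}(C_{L,n}^\circ)[\pi]\to0,
\end{equation*}
we obtain
\begin{equation*}
\deg_{d+a}\mu_*\F=\sum_{L,i}(-1)^{i+\dim L}\deg_a\Big(k(G)\otimes_{k[G]}\overline{H^i(C_{L,n})}\Big).
\end{equation*}
By Lemma \ref{levels}, the modules on the right have finite dimension over $k(G)$, at most $\rk H^i(C_L)$. If $a>0$, the right hand side is thus zero, while the left hand side is positive. So $a=0$, and $\deg_d\mu_*\F\leq\sum_{L,i}\rk H^i(C_L)$ for every $n$.
\end{proof}

\section{Constructibility on projective varieties}
Until the end of the proof of Theorem \ref{generic}, let $\M$ be any coadmissible $\Dc_\PP$-module satisfying the conclusion of Theorem \ref{bounded}. Put $r=\rk\M$, and fix $n_0$ with $\rk\M_{n_0}=r$. We call a coherent sheaf on $T^*\PP_k$ \textbf{pure} if it has no non-zero subsheaf with support of dimension less than $d$.
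\begin{lemma}\label{pure}
We have $\mathcal{E}xt^i_{\D_n}(\M_n,\D_n)=0$ for $i\neq d$. For $n>n_0$, there is a lattice $\M_n^\circ$ with pure reduction such that $\pi^n\mathcal{T}_\PP$ annihilates the stalk of $\M_n^\circ/\pi^{n-n_0}$ at the generic point of $\PP_k$.
\end{lemma}
\begin{proof}
Start with any lattice, with reduction $\F$, and let $\E^i$ be its $i$th Ext sheaf with values in $\D_n^\circ$. There are exact sequences
\begin{equation*}
\mathcal{E}xt^{i-1}(\F,\OO)\to\E^i\xrightarrow{\pi}\E^i\to\mathcal{E}xt^i(\F,\OO),
\end{equation*}
where $\OO=\OO_{T^*\PP_k}$. The last term vanishes for $i<d$, and has dimension less than $d$ for $i>d$. With \eqref{bernstein}, this gives the first claim. It also shows that $\E^d$ is $\pi$-torsionfree, and that $\E^d/\pi$ embeds in $\mathcal{E}xt^d(\F,\OO)$. The latter is pure, being locally the sheaf of homomorphisms from $\F$ to a complete intersection of codimension $d$. Dualizing twice, we obtain a lattice $\M'\subset\M_n$ with pure reduction.

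Identify $F\widehat{\otimes}\M_n$ with $F\widehat{\otimes}\M_{n_0}$. A lattice of $\M_{n_0}$ gives an $\OO_F$-lattice $E$ in this space which is stable under $\pi^{n_0}\mathcal{T}_\PP$. Rescale $\M'$ so that $\OO_F\widehat{\otimes}\M'\supseteq E$, and let $\M_n^\circ\subseteq\M'$ be the preimage of $E$. This is a lattice with $\OO_F\widehat{\otimes}\M_n^\circ=E$, which gives the annihilation property. Its reduction embeds in $\M'/\pi\oplus E/\pi$, and is therefore pure.
\end{proof}
Let $B=\Sym_R\g$ and $\mathfrak{b}=\g B$. By \eqref{comm}, $B$ acts on $\mathcal{G}_n=\M_n^\circ/\pi^{n-n_0}$ through $\mu$. Let $I_n\subseteq B$ be the annihilator.
\begin{lemma}\label{samuel}
There is a constant $C$ such that the $R$-module $B/(I_n+\mathfrak{b}^j)$ is generated by at most $Cj^d$ elements, for all $n>n_0$ and $j\geq1$.
\end{lemma}
\begin{proof}
The claim concerns the coherent sheaves $\mathcal{G}_n$ on $T^*\PP$, so we can assume that $k$ is infinite, by a flat extension of $R$ preserving the uniformizer. Put $R_n=R/\pi^{n-n_0}$. Choose a linear map $y:\g^*\to\mathbb{A}^d$ over $R$ which is finite on $\mu(\Supp\mathcal{G}_n)$.

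Over $\mathbb{A}^d\setminus\{0\}$, the map $y\mu$ is finite on $\Supp\mathcal{G}_n$. There $(y\mu)_*\mathcal{G}_n$ is flat over $R_n$, and by purity its reduction is torsionfree, of some rank $e\leq e(\M_n)$. So it is locally free of rank $e$ outside a subset of codimension at least two in $\mathbb{A}^d_{R_n}$. The characteristic polynomial $Q_z$ of any $z\in\g$ on this bundle thus has coefficients in $R_n[y]$.

By Cayley--Hamilton, $Q_z(z)$ annihilates $\mathcal{G}_n$ at the generic point of each component of its support other than the zero section. At the generic point of the zero section, $z$ acts as zero by Lemma \ref{pure}. Since $\mathcal{G}_n$ is an iterated extension of pure sheaves, $zQ_z(z)$ annihilates $\mathcal{G}_n$. Letting $z$ run through a basis of $\g$, we see that $B/I_n$ is generated over $R[y]$ by $(e+1)^{\dim\g}$ elements, and the claim follows.
\end{proof}
Fix a non-principal ultrafilter $\omega$ on $\{n: n>n_0\}$. If $f$ is a homogeneous form over $R$ and $b\geq0$, we write $V_b(f)=\{|f|\geq|\pi|^b\}\subseteq\PP$, using homogeneous coordinates of norm one. On each standard chart, finite intersections of such sets are $\pi^m\mathcal{T}_\PP$-accessible affinoids for all $m>b$ (see \cite[subsection 2.2]{BB}). So $\M_m$ is defined on them, and is a sheaf for finite coverings by them. We call $f$ primitive if $\overline{f}\neq0$.
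\begin{lemma}\label{limit}
There are primitive forms $f_n$, all of the same degree, with the following property. For each $b\geq0$ there is $l\geq0$ such that for $\omega$-almost all $n$, the restriction of $\M_{n-l}$ to $V_b(f_n)$ is a vector bundle of rank $r$.
\end{lemma}
\begin{proof}
Let $R^*$ be the ring of sequences in $R$ modulo those tending to zero along $\omega$. It is a discrete valuation ring with uniformizer $\pi$, with fraction field $K^*$ say. A sequence $\varphi_n\in I_n$ defines, coefficient by coefficient, a power series in $R^*[[\g^*]]$. Let $I^*$ be the $R^*[\g^*]$-module of these series, and let $J\subseteq K^*[\g^*]$ be the ideal generated by their lowest homogeneous parts.

By Lemma \ref{samuel}, one set of at most $Cj^d$ monomials generates $B/(I_n+\mathfrak{b}^j)$ for almost all $n$. It then spans the polynomials of degree less than $j$ modulo truncations of elements of $I^*$. So $\dim_{K^*}K^*[\g^*]/(J+\mathfrak{b}^j)\leq Cj^d$, and the cone $V(J)$ has dimension at most $d$. The subvariety of $\PP(T^*\PP_{K^*})$ defined by $J$ has dimension at most $d-1$, so its image in $\PP_{K^*}$ lies in a hypersurface $f^*=0$, with $f^*$ primitive over $R^*$.

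Work on a standard chart, with coordinates $x,\xi$ on $T^*\PP$. By the Nullstellensatz, after replacing $f^*$ by a power, there is $j$ such that $f^*\xi^\beta\in JK^*[x,\xi]$ whenever $|\beta|=j$. Take the part of $\xi$-degree $j$ of such a relation, clear denominators, and replace lowest parts by the series they come from. This gives $a\geq0$ with
\begin{equation*}
\pi^af^*\xi^\beta\in R^*[x,\xi]\,I^*\quad\text{modulo }(\xi)^{j+1}.
\end{equation*}
We can use the same $f^*$, $j$, $a$ on all charts. Represent $f^*$ by primitive forms $f_n$. The relations above involve finitely many coefficients, so for each $N$ we have, for almost all $n$,
\begin{equation}\label{relation}
\pi^af_n\xi^\beta\in I_nR[x,\xi]+(\xi)^{j+1}+(\pi^N)\qquad(|\beta|=j).
\end{equation}

Take $l=a+b+1$ and $N=a+b+lj+1$. Let $n$ satisfy \eqref{relation}, with $n-n_0\geq N$ and $m:=n-l>\max(b,n_0)$. Let $v_1,\dots,v_s$ generate $\M_n^\circ$ on the chart, and let $V$ be the part of $V_b(f_n)$ in the chart, with formal model $\mathcal{B}=R\langle x,\pi^b/f_n\rangle$. Let $P\subset\M_m(V)$ be the lattice generated by the $v_i$ over $\mathcal{B}\langle\zeta\rangle$, where $\zeta=\pi^m\partial$. The variable $\xi$ acts as $\pi^l\zeta$. Applying \eqref{relation} to $v_i$ and dividing by $\pi^{a+lj}f_n$, we find
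\begin{equation*}
\zeta^\beta v_i\in\pi^{l-a-b}P+\pi^{N-a-b-lj}P=\pi P\qquad(|\beta|=j).
\end{equation*}
So $P/\pi$ is generated over $\mathcal{B}$ by the $\zeta^\beta v_i$ with $|\beta|<j$, and by completeness so is $P$. Hence $\M_m(V)$ is a finite $\OO(V)$-module with a connection, and thus a vector bundle.

Finally, $V$ is connected: in the Berkovich polydisk, each point is joined to the Gauss point by a path along which $|f_n|$ does not decrease. The rank of the bundle is therefore $\rk\M_m=r$.
\end{proof}
\begin{theorem}\label{generic}
There is a non-zero form $f$ over $K$ such that $\M$ is an integrable connection on $\{f\neq0\}\subseteq\PP$.
\end{theorem}
\begin{proof}
Let $H$ be the $R$-module of forms of the same degree as the $f_n$. As $H/\pi^N$ has finite length, there is a smallest module $H_N$ among the $\pi^NH+\sum_{n\in\Omega}Rf_n$ with $\Omega\in\omega$. We have $H_{N+1}+\pi^NH=H_N$ and $H_1\neq\pi H$, so by completeness there is a primitive $f\in\bigcap_NH_N$. From $f\in H_{b+1}$ we get:
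\begin{equation}\label{cover}
\text{for each }\Omega\in\omega,\text{ finitely many }V_b(f_n)\text{ with }n\in\Omega\text{ cover }V_b(f).
\end{equation}
The $V_b(f)$ form an admissible covering of $\{f\neq0\}$. Fix $b$, and let $l$ and $\Omega\in\omega$ be given by Lemma \ref{limit}. By \eqref{cover}, it suffices to treat the intersection $U$ of a standard chart with $V_b(f)\cap V_b(f_n)$, for one $n\in\Omega$ at a time.

The module $\M_{n-l}(U)$ defines an integrable connection $\E$ of rank $r$ on $U$. By \cite[Proposition 6.2]{AW2}, $\E$ is coadmissible, with $\E_m=\E$ for large $m$. The morphism $\M|_U\to\E$ has dense image, so it is surjective. Let $\N$ be its kernel.

For large $n'\in\Omega$, the map $\M_{n'-l}\to\E$ is a surjection of vector bundles of rank $r$ over $U\cap V_b(f_{n'})$. Hence $\N_{n'-l}$ vanishes there, and so does $\N_m$ for $b<m\leq n'-l$. For any fixed $m>b$, finitely many of these sets cover $U$ by \eqref{cover}. Thus $\N_m=0$ for all $m>b$, and $\M|_U\cong\E$.
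\end{proof}
We can now prove Theorem \ref{intromain}. Only $0$-holonomicity is needed.
\begin{theorem}\label{main}
Let $X$ be a smooth projective $K$-variety and let $\M$ be a $0$-holonomic $\Dc_X$-module. Then $\M$ is weakly holonomic and has finite length. Each non-empty closed subvariety $Y\subseteq X$ contains a non-empty smooth Zariski open subset $i: U\to X$ such that the cohomology sheaves of $i^!\M$ are integrable connections. In particular, $X$ has a finite partition into such subvarieties $U$.
\end{theorem}
\begin{proof}
Embed $X$ in some $\PP^d$ with $d\geq2$ and $p\nmid d+1$. Kashiwara's equivalence respects length and weak holonomicity (see \cite{ABW}), so for the first claim we can take $X=\PP$. Weak holonomicity follows from Theorem \ref{bounded}, Lemma \ref{pure} and \cite[Lemma 8.4]{ST}. Given a strictly increasing chain of length $\ell$ of coadmissible submodules, all its successive quotients have non-zero $n$th level for large $n$. Then $\ell\leq e(\M_n)$, which is bounded.

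Next, we show that a $0$-holonomic module $\M$ on a connected smooth projective $X$ is an integrable connection on a dense Zariski open subset. Choose $s$ such that $d=\dim X+s$ satisfies $d\geq2$ and $p\nmid d+1$, and choose a finite surjection $\rho: X\times\PP^s\to\PP^d$. Let $\M'$ be the pullback of $\M$ to $X\times\PP^s$. By Lemma \ref{subquot} and Theorems \ref{bounded} and \ref{generic}, the cohomology of $\rho_+\M'$ is $\OO$-coherent on a dense open subset. Where $\rho$ is \'etale, $\rho_+=\rho_*$. So $\M'$ is $\OO$-coherent on a dense open subset $U'$, and we pull back to a section $X\times\{c\}$ meeting $U'$.

Given $Y$, let $h: Y'\to X$ be a projective resolution of one of its irreducible components. We apply the above to the finitely many cohomology sheaves of $h^!\M$, and shrink the resulting open set until it maps isomorphically onto an open subset of $Y$. The partition is obtained by Noetherian induction.
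\end{proof}
\begin{theorem}\label{simples}
Let $\M$ be as in Theorem \ref{main}, and let $\mathcal{S}$ be one of its composition factors. Then there are a divisor complement $j: X'\to X$, a smooth connected closed algebraic subvariety $i: U\to X'$ and a simple integrable connection $\E$ on $U$ such that $j_*i_+\E$ is coadmissible, and $\mathcal{S}$ is its smallest non-zero coadmissible submodule.
\end{theorem}
\begin{proof}
By Lemma \ref{subquot}, $\mathcal{S}$ is $0$-holonomic. Let $Y$ be the smallest Zariski closed subset outside which $\mathcal{S}$ vanishes. By Theorem \ref{main} and Kashiwara's equivalence, we can choose $X'$ such that $U=Y\cap X'$ is non-empty, smooth and connected, and $\mathcal{S}|_{X'}=i_+\E$ for an integrable connection $\E$. By minimality of $Y$, $\E\neq0$. So $\mathcal{S}$ embeds in $j_*i_+\E$, which is coadmissible by $0$-holonomicity.

A non-zero coadmissible submodule of $j_*i_+\E$ has non-zero restriction to $X'$. It therefore meets $\mathcal{S}$, and so contains it. By Lemma \ref{subquot}, this applies to $j_*i_+\E'$ for each non-zero subconnection $\E'\subseteq\E$. Restricting to $X'$ gives $\E'=\E$.
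\end{proof}

\section{A holonomic module of infinite length on the bidisk}
Suppose now that $k$ is finite or countable, and let $X=\Sp K\langle x,y\rangle$. As in the example of infinite length in \cite{ABW}, we use connections which cannot be seen at low levels. We place them on curves which eventually avoid the critical values of any given morphism.

Let $q_1,q_2,\ldots\in R[x,y]$ be lifts of all non-zero elements of $k[x,y]$, and put $P_i=xq_1\cdots q_i$. Choose $c_i\in R^\times$ which is not one of the finitely many critical values of $P_i$. As $P_i-c_i$ has non-constant reduction,
\begin{equation*}
\iota_i: Z_i=\{P_i=c_i\}\to X
\end{equation*}
is a non-empty smooth curve. We have $|q_j|=1$ on $Z_i$ for all $j\leq i$.

The vector field $\theta_i=(\partial_yP_i)\partial_x-(\partial_xP_i)\partial_y$ trivializes the tangent bundle of $Z_i$. Let $\E^{(i)}=\OO_{Z_i}e$ be the connection with $\theta_ie=\pi^{-i}e$, and let $\M^{(i)}=\iota_{i+}\E^{(i)}$. This is a non-zero holonomic module, generated by the section $e\otimes(P_i-c_i)^{-1}$. That section is killed by $\pi^i\theta_i-1$, which is a unit in $\D_n(X)$ for $n<i$. So $(\M^{(i)})_i$ is a null sequence in the sense of Appendix B, and
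\begin{equation*}
\M=\prod_{i\geq1}\M^{(i)}
\end{equation*}
is coadmissible.

The next lemma is a form of generic smoothness over the Gauss point, an idea used by Bhatt--Hansen \cite{BH}.
\begin{lemma}\label{sard}
Let $Y$ be smooth and quasi-compact, and let $h: Y\to X$ be any morphism. There is an admissible covering $Y=Y_1\cup Y_2$ by quasi-compact opens such that $h|_{Y_2}$ is smooth and $h(Y_1)$ meets only finitely many $Z_i$.
\end{lemma}
\begin{proof}
Let $\Sp B\subseteq Y$ be an affinoid open, and let $I\subseteq B$ be the ideal of the vanishing locus of $h^*(\mathrm{d}x\wedge\mathrm{d}y)$, which is the locus where $h$ is not smooth. Let $F$ be the completed fraction field of $\OO(X)$.

Suppose that the $F$-affinoid algebra $(B/I)\widehat{\otimes}_{\OO(X)}F$ is non-zero. Then it maps to a finite extension $F'$ of $F$. The derivations $\partial_x$, $\partial_y$ extend continuously to $F'$. They induce a $B$-linear map $\Omega_B^2\to F'$ sending $h^*(\mathrm{d}x\wedge\mathrm{d}y)$ to $1$. This is absurd, as that form lies in $I\Omega_B^2$.

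So if $\mathcal{B}$ is a $\pi$-torsionfree formal model of $B/I$ over $R\langle x,y\rangle$, then $(\mathcal{B}/\pi)\otimes k(x,y)=0$. In other words, some $q_j$ lies in $\pi\mathcal{B}$. Taking a product over a finite affinoid covering, we find $j$ with $|q_j\circ h|\leq|\pi|$ wherever $h$ is not smooth. Put $Y_1=\{|q_j\circ h|^2\leq|\pi|\}$ and $Y_2=\{|q_j\circ h|^2\geq|\pi|\}$.
\end{proof}
\begin{proposition}\label{ishol}
The module $\M$ is holonomic.
\end{proposition}
\begin{proof}
For a smooth affinoid $Y$, consider the sequences $(g_+h^!\N^{(i)})_i$, where $Y'$ is smooth and connected, $g: Y'\to Y$ is projective, $h: Y'\to X$ is arbitrary, and $(\N^{(i)})$ is either $(\M^{(i)})$ or $(\DD\M^{(i)})$. Let $\mathcal{A}(Y)$ be the smallest class of sequences of holonomic complexes which contains these generators and is closed under shifts, under termwise isomorphisms and cones, and under changing finitely many terms.

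Apply Lemma \ref{sard} to $h$. For large $i$, the complex $h^!\N^{(i)}$ vanishes on $Y_1$, and it is a smooth pullback on $Y_2$. By Lemma \ref{null}, the generators are thus null sequences, and so are all members of $\mathcal{A}(Y)$. We check that the classes $\mathcal{A}(Y)$ are stable under the three functors in the definition of holonomicity. It suffices to do so on generators.

For pullback along a smooth morphism of affinoids, this is base change.

For duality, note that for large $i$ both $\DD h^!\N^{(i)}$ and $h^!\DD\N^{(i)}$ vanish on $Y_1$, so they are the direct images of their restrictions to $Y_2$. These restrictions agree up to a fixed shift by Theorem \ref{bode}.(i), and $\DD$ commutes with $g_+$ by Theorem \ref{bode}.(iii).

Let $Z\subset Y$ be a divisor with complement $j$. If $g^{-1}Z=Y'$, then $j_+j^!$ kills the generator. Otherwise, choose by \cite{Temkin} a projective $\rho: Y''\to Y'$, with $Y''$ smooth, which is an isomorphism outside $g^{-1}Z$ and such that the preimage $Z''$ of $Z$ is a strict normal crossings divisor. Writing $j''$ for its complement, we have
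\begin{equation*}
j_+j^!g_+h^!\N^{(i)}\cong(g\rho)_+j''_+j''^!(h\rho)^!\N^{(i)}.
\end{equation*}
By the localization and Mayer--Vietoris triangles \cite[Propositions 3.2, 3.3]{Hol}, the functor $j''_+j''^!$ on holonomic complexes is built by finitely many cones from the identity and the functors $\iota_+\iota^!$, where $\iota$ runs through the intersections of components of $Z''$. These intersections are smooth, so each such functor yields a finite sum of generators. Thus $j_+j^!$ and $\RG_Z$ preserve $\mathcal{A}(Y)$.

Now let $\Phi$ be any finite succession of the three functors. Being a $\mathcal{C}$-complex is local, so we can assume that all spaces involved are affinoid. Then the sequence obtained from $(\M^{(i)})$ is null at each stage. By Lemma \ref{null} and induction, $\Phi\M\cong\prod\Phi\M^{(i)}$ is a $\mathcal{C}$-complex.
\end{proof}
\begin{theorem}\label{exotic}
The holonomic module $\M$ has infinite length, and is not an integrable connection on any non-empty Zariski open subset of $X$. Moreover, $\M\widetilde{\otimes}^{\mathbb{L}}_{\OO_X}\DD\M$ does not have coadmissible cohomology.
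\end{theorem}
\begin{proof}
Each finite sum of the $\M^{(i)}$ is a direct summand of $\M$, so the length is infinite. A proper Zariski closed subset of $X$ lies in $\{|q_j|<1\}$ for some $j$. Its complement contains $Z_j$, along which $\M$ has $\OO_X$-torsion.

Write the tensor product as the pullback of the exterior product along the diagonal (\cite[subsection 3.2]{Hol}). As $\DD\M^{(i)}=\iota_{i+}\E^{(i)\vee}$, base change gives
\begin{equation*}
\M^{(i)}\widetilde{\otimes}^{\mathbb{L}}_{\OO_X}\DD\M^{(i)}\cong\iota_{i+}\OO_{Z_i}[1].
\end{equation*}
So each finite sum of the $\iota_{i+}\OO_{Z_i}$ is a direct summand of $H^{-1}(\M\widetilde{\otimes}^{\mathbb{L}}_{\OO_X}\DD\M)$.

The global sections $\OO(X\setminus Z_i)/\OO(X)$ of $\iota_{i+}\OO_{Z_i}$ map non-trivially to the $\D_1(X)$-module $\OO(\{|P_i-c_i|=1\})/\OO(X)$. Hence the first level of $\iota_{i+}\OO_{Z_i}$ is non-zero for every $i$. This sequence is not null, so $H^{-1}$ is not coadmissible by Lemma \ref{null}.
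\end{proof}

\appendix
\section{Two estimates over the Tate algebra}
Let $A=K\langle t\rangle$, with the Gauss norm, and let $F_1$ be its completed fraction field.
\begin{lemma}\label{minors}
Let $V$ be a Banach $A$-module with an orthonormal basis, and let $\Phi,\Phi_1: A^l\to V$ be $A$-linear maps with $\|\Phi z\|\geq\epsilon\|z\|$ for all $z$ and $\|\Phi-\Phi_1\|<\epsilon$. Suppose that the image of the $i$th basis vector under $\Phi_1$ has finitely many non-zero coordinates, all of them polynomials of degree at most $w_i$. Then there is $\Delta\in A$ of norm one with $\deg\overline{\Delta}\leq\sum w_i$ such that
\begin{equation*}
\|\Phi_cz\|\geq\epsilon\,|\Delta(c)|\,\|z\|\quad\text{for all }c\in R,\ z\in K^l.
\end{equation*}
\end{lemma}
\begin{proof}
The lower bound also holds for $\Phi_1$, and it persists over $F_1$. Choose a projection $q: V\to A^l$ onto $l$ coordinates for which $|\det q\Phi_1|$ is maximal. By Cramer's rule, $\|q\Phi_1z\|=\|\Phi_1z\|$ for $z\in F_1^l$, so $\|(q\Phi_1)^{-1}\|\leq\epsilon^{-1}$ over $F_1$. Hence $q\Phi=q\Phi_1(1+u)$ with $\|u\|<1$.

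Let $\Delta$ be a scalar multiple of $\det q\Phi$ of norm one. It has the same reduction as the corresponding multiple of $\det q\Phi_1$, which is a polynomial of degree at most $\sum w_i$. The matrix $\Delta\cdot(q\Phi)^{-1}$ has norm at most $\epsilon^{-1}$, and has entries in $A$, being a scalar multiple of the adjugate. Its product with $q\Phi$ is $\Delta$, and we evaluate this identity at $c$.
\end{proof}
\begin{lemma}\label{capacity}
Let $\Delta_T\in A$ be of norm one, with $\deg\overline{\Delta}_T\leq\delta T+O(1)$. Then each ball $c_0+\pi^sR\subseteq R$ contains some $c$ with $\liminf_T\val(\Delta_T(c))/T\leq(s+2)\delta$.
\end{lemma}
\begin{proof}
Let $\nu$ be the distribution of $c_0+\sum_{j\geq s}\varepsilon_j\pi^j$, where the $\varepsilon_j\in\{0,1\}$ are independent and uniform. For $\beta\in\overline{K}$, the set $\{c:\val(c-\beta)\geq s+j\}$ has measure at most $2^{-j}$, so $\int\val(c-\beta)\,\mathrm{d}\nu\leq s+2$. By Weierstrass preparation,
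\begin{equation*}
\int\val\Delta_T(c)\,\mathrm{d}\nu\leq(s+2)\deg\overline{\Delta}_T.
\end{equation*}
The integrands are non-negative, and the claim follows from Fatou's lemma.
\end{proof}

\section{Null sequences}
Let $Y$ be smooth and quasi-compact. Fix a finite affinoid covering of $Y$ with free Lie lattices, so that levels are defined on each of its members.
\begin{definition}
A sequence of $\mathcal{C}$-complexes $\N^{(i)}$ on $Y$, with cohomology in a fixed bounded range of degrees, is \textbf{null} if for each $n$, the $n$th levels of $\N^{(i)}$ vanish for all but finitely many $i$.
\end{definition}
\begin{lemma}\label{null}\leavevmode
\begin{enumerate}[(i)]
\item A sequence is null if and only if there is a $\mathcal{C}$-complex which has each $\N^{(1)}\oplus\dots\oplus\N^{(j)}$ as a direct summand. In this case, $\prod\N^{(i)}$ is a $\mathcal{C}$-complex.
\item Being null is local and independent of the choices made. It is preserved by $\DD$, by smooth pullback and by projective direct image.
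\item The functors $\DD$, $\RG_Z$ and $f^!$, for $f$ a smooth morphism of quasi-compact spaces, commute with the product of a null sequence.
\end{enumerate}
\end{lemma}
\begin{proof}
Products are exact on sections, and coadmissible modules have no higher cohomology on affinoids. So the cohomology sheaves of $\prod\N^{(i)}$ are the products of the cohomology sheaves. For a null sequence of modules on an affinoid,
\begin{equation*}
\prod_iN^{(i)}=\varprojlim_n\bigoplus_iN_n^{(i)}
\end{equation*}
is coadmissible, as each of the sums is finite. Conversely, a Noetherian module has finite uniform dimension, so it cannot contain direct sums of arbitrarily many non-zero modules. This proves (i), and (ii) follows from (i) and Theorem \ref{bode}.(i).

Each level of $\DD\N$ or $f^!\N$ is determined by a single level of $\N$. So any given level of $\DD$ or $f^!$ applied to $\prod_{i>j}\N^{(i)}$ vanishes for large $j$, which proves (iii) for these functors. Finally, restriction to an open subset and its derived direct image both have left adjoints, so $\RG_Z$ commutes with all products.
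\end{proof}

\end{document}
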